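\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hm}{\mathcal{H}^m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[The fractional Allen--Cahn equation up to dimension 7]{Stable solutions of the fractional Allen--Cahn equation with Euclidean energy growth up to dimension 7}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the stable solutions of $(-\Delta)^su=u-u^3$ in $\R^n$ whose energy in $B_R$ grows at most like $R^{n-1}$.

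For every $s\in(\frac12,1)$ and every $n\leq7$, we prove that they are one-dimensional. This is the fractional form of the weak stable De Giorgi conjecture. It follows that monotone solutions with the same growth are one-dimensional for $n\leq8$, with no assumption on their limits at infinity.
\end{abstract}

\maketitle

\section{Introduction and results}

Given $s\in(\frac12,1)$, we are interested in the fractional Allen--Cahn equation
\begin{equation}\label{eq}
(-\Delta)^su=u-u^3,\qquad |u|\leq1\qquad\text{in }\R^n,
\end{equation}
where
\[(-\Delta)^su(x)=\mathrm{PV}\int_{\R^n}\bigl(u(x)-u(z)\bigr)K(x-z)\,dz,\qquad K(z)=c_{n,s}|z|^{-n-2s}.\]
A solution is \emph{stable} if
\begin{equation}\label{stable}
\int_{\R^n}(1-3u^2)\eta^2\,dx\leq\int_{\R^n}\bigl|(-\Delta)^{s/2}\eta\bigr|^2dx\qquad\text{for all }\eta\in H^s(\R^n).
\end{equation}
We say that it has \emph{Euclidean energy growth} if
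\begin{equation}\label{growth}
\int_{B_R}(1-u^2)^2\,dx\leq CR^{n-1}\qquad\text{for all }R\geq1.
\end{equation}
The basic examples are the constants $\pm1$ and the \emph{layers} $u_0(\omega\cdot x+t)$. Here $|\omega|=1$, and $u_0$ is the increasing solution in $\R$ with limits $\pm1$, which is unique up to translations \cite{CSi}.

When $s=1$, De Giorgi conjectured that solutions which are increasing in one direction are layers if $n\leq8$. This was proved for $n\leq3$ in \cite{GG,AC}, and for $n\leq 8$ in \cite{Sa1} when the limits in that direction are $\pm1$. The stable De Giorgi conjecture asserts that stable solutions are one-dimensional if $n\leq7$, and the same assertion under \eqref{growth} is known as the weak stable De Giorgi conjecture. These questions have been answered only very recently. See \cite{FlS,L2} for the weak conjecture, \cite{L1,CFFFS} for stable solutions in $\R^3$, and the preprint \cite{OA} for stable solutions in $\R^7$.

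For the fractional Laplacian, the monotone and stable conjectures are formulated in \cite[Section 1]{CCS}. Stable solutions in $\R^2$ were classified in \cite{CSi,SiV}, and monotone solutions in $\R^3$, for $s\geq\frac12$, in \cite{CC}. Figalli and Serra \cite{FS} classified stable solutions in $\R^3$ for $s=\frac12$. For $s<\frac12$ the problem reduces to one on nonlocal minimal cones \cite{CCS}, which has been studied for $s$ close to $\frac12$ in \cite{CDSV,DSTV}. In the range $s>\frac12$, Savin \cite{Sa2} classified minimizers for $n\leq7$, and monotone solutions with limits $\pm1$ for $n\leq8$. In this range we know of no classification of stable solutions in any dimension $n\geq4$, even under \eqref{growth}.

Here we prove the weak stable conjecture for all $s\in(\frac12,1)$, in all the conjectured dimensions.

\begin{thm}\label{main}
Let $s\in(\frac12,1)$ and $n\leq7$, and let $u$ be a stable solution of \eqref{eq} which satisfies \eqref{growth}. Then $u\equiv\pm1$ or $u$ is a layer.
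\end{thm}

Minimizers are stable and satisfy \eqref{growth}, see \cite{CC,SV2}. Thus Theorem \ref{main} contains the classification of minimizers in \cite{Sa2}. It also allows us to replace the assumption on the limits of a monotone solution by the weaker assumption \eqref{growth}.

\begin{cor}\label{cor}
Let $s\in(\frac12,1)$ and $n\leq8$. Every solution of \eqref{eq} which satisfies $\partial_{x_n}u>0$ and \eqref{growth} is a layer.
\end{cor}

We stress that \eqref{growth} is a hypothesis, so the two conjectures without a growth condition are not proved here. Our results reduce them to the bound \eqref{growth}.

Let us describe the proof. Seen from far away, the zero set of $u$ is a hyperplane with some multiplicity $N$, and the difficulty is to exclude $N\geq2$. We show that, at distance $R$, the $N$ sheets are separated by gaps of size $R^{2/(1+2s)}$. The rescaled sheets form a stable solution of a system of Toda type in $\R^{n-1}$, and the logarithms of the gaps satisfy an inequality of Gelfand type.

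We then apply the idea used by Ros-Oton \cite{RO} for the fractional Gelfand problem, which goes back to \cite{DDM}. One takes a power function $\psi$ in the stability condition, tests the equation with $\psi^2$, the fundamental solution, and compares the outcome with a logarithmic lower bound. The two are incompatible in low dimensions. For a single equation $\Delta v=v^{-p}$, related Liouville theorems appear in \cite{Me,MW}.

The reduction of interacting sheets to a stable Toda system is due to Wang and Wei \cite{WW} for $s=1$. For nonlocal minimal surfaces the corresponding system was found in \cite{DPW} and exploited in \cite{CDSV,DSTV}, and the interaction law for \eqref{eq} appears in the construction of \cite{CLW}. The derivations in \cite{WW,CDSV} start from smooth sheets with bounded curvature. In our case the sheets may be joined by as many as $R^{n-3}$ small necks in $B_R$. The main point of this paper is to derive the system in spite of this. It is possible because the total attraction between sheets, of size $R^{n-3}R^{2/(1+2s)}$, is much larger than the effect of the necks. We number the sheets by a topological argument, and we read their equations from the stress tensor.

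Section \ref{sec2} collects density estimates and consequences of stability. In Section \ref{sec3} we describe the blow-downs of $u$ and construct the sheets, and in Section \ref{sec4} we find their equations. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec5}.

\section{Some preliminaries and remarks}\label{sec2}

From now on $u$ is as in Theorem \ref{main}. It is smooth, with bounded derivatives. Constants may depend on $u$, but not on the centers or radii of balls, and radii are at least $1$. Both \eqref{stable} and \eqref{growth} are preserved when we add variables on which $u$ does not depend, so we take $n=7$. We write $x=(x',x_n)$, we denote balls of $\R^{n-1}$ by $B'$, and we set
\[m=n-1,\qquad\alpha=2s\in(1,2),\qquad\vartheta=\frac{\alpha-1}{\alpha+1}<\frac13,\qquad W(u)=\tfrac14(1-u^2)^2.\]
The constant $c_\alpha$ is defined by $\int_{\R^m}K(z',t)\,dz'=c_\alpha|t|^{-1-\alpha}$.

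Let $U(\cdot,y)=P_y*u$, with $P_y(z)=cy^\alpha(|z|^2+y^2)^{-(n+\alpha)/2}$, be the extension of \cite{CaS}. Let $d\lambda=c'y^{1-\alpha}dy$ on $(0,\infty)$, where $c'$ is such that $-c'y^{1-\alpha}U_y\to(-\Delta)^su$ as $y\to0$. The formula for $P_y$ gives $|\nabla_xU|\leq C(1+y)^{-1}$ and
\begin{equation}\label{Uy}
|U_y|\leq C\min\{y^{\alpha-1}D,\,y^{-1}\},\qquad D(x)=\int\frac{|2u(x)-u(x+z)-u(x-z)|}{|z|^{n+\alpha}}\,dz.
\end{equation}
We define the following functions of $x$:
\begin{gather*}
\E=W(u)+\frac12\int|\nabla U|^2d\lambda,\qquad Q=\int\nabla_xU\otimes\nabla_xU\,d\lambda,\\
b=\tr Q,\qquad \xi=\E-b,\qquad T=\E\,\mathrm{Id}-Q.
\end{gather*}
They are all bounded by $C\E$. Multiplying $\dv(y^{1-\alpha}\nabla U)=0$ by $\nabla_xU$, integrating in $y$, and using \eqref{eq}, we get
\begin{equation}\label{divT}
\dv T=0.
\end{equation}
In particular, $\Phi(x,R)=R^{-m}\int_{B_R(x)}\E$ satisfies
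\begin{equation}\label{mono}
\partial_R\Phi=R^{-m}\int_{\partial B_R(x)}Q\nu\cdot\nu+R^{-m-1}\int_{B_R(x)}\xi\geq-R^{-m-1}\int_{B_R(x)}|\xi|.
\end{equation}
We also set
\begin{gather*}
\rho=|\nabla u|,\qquad I=\{|u|\leq\tfrac9{10}\},\qquad\delta=1+\dist(\cdot,I),\qquad J=\{\delta<2\},\\
\kappa_0(z)=(1+|z|)^{-n-\alpha},\qquad\kappa_1(z)=(1+|z|)^{-m-\alpha}.
\end{gather*}
Note that $\kappa_1\in L^1(\R^n)$, because $\alpha>1$.

\begin{lem}\label{point}
Every directional derivative $w$ of $u$ satisfies $|w|+|\nabla w|\leq C\kappa_0*|w|$. Moreover,
\[\rho\leq C\kappa_0*\chi_J,\qquad D+(1-|u|)+\E\leq C\kappa_1*\chi_J.\]
\end{lem}

\begin{proof}
Let $\mathcal G>0$ be the kernel of $((-\Delta)^s+1)^{-1}$. Both $\mathcal G$ and $|\nabla\mathcal G|$ belong to $L^p$ for some $p>1$, and are at most $C\kappa_0$ outside $B_1$. We have $w=\mathcal G*((2-3u^2)w)$. Iterating this identity finitely many times gives $|w|\leq C\kappa_0*|w|$, and differentiating it gives the bound for $\nabla w$. By Kato's inequality, $(-\Delta)^s\rho+\rho\leq(2-3u^2)\rho\leq C\chi_I$. Hence $\rho\leq C\mathcal G*\chi_I\leq C\kappa_0*\chi_J$.

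Integrating $\nabla u$ along rays,
\[D(x)\leq C\sup_{B_1(x)}|D^2u|+C\int\frac{\rho(x+z)}{|z|^{m}(1+|z|)^{\alpha}}\,dz\leq C\kappa_1*\chi_J(x).\]
Outside $I$ we have $1-|u|\leq C|u-u^3|\leq CD$, and \eqref{Uy} gives $\int U_y^2d\lambda\leq CD$. Finally, since $P_y*\kappa_0\leq CP_{1+y}$,
\begin{equation}\label{bbound}
b\leq C\int\frac{P_y*\rho}{1+y}\,d\lambda\leq C\kappa_1*\chi_J.\qedhere
\end{equation}
\end{proof}

If $I$ is empty then $u\equiv\pm1$. So we assume, after a translation, that $0\in I$. By the strong maximum principle, applied to limits of translates of $u$,
\begin{equation}\label{Wlow}
W(u)\geq c_L>0\quad\text{in }\{\delta\leq L\},\qquad\text{for every }L.
\end{equation}
Let
\[\mu(x,R)=R^{-m}|J\cap B_R(x)|,\qquad M(x,R)=\sum_{j\geq0}2^{-j}\mu(x,2^jR).\]
Then $\mu\leq C\Phi$ by \eqref{Wlow}. Splitting $J$ into $J\cap B_{2R}(x)$ and dyadic annuli, we find
\begin{equation}\label{tail}
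\int_{B_R(x)\cap\{\delta\geq t\}}\kappa_1*\chi_J\leq Ct^{1-\alpha}R^mM(x,R)\qquad\text{for }1\leq t\leq R.
\end{equation}

The next lemma holds in every dimension. The use of stability to bound $\nabla\xi$ is an idea of Tonegawa \cite{To}.

\begin{lem}\label{upper}
For all $x$ and $R$ we have $\Phi(x,R)\leq C$ and $\int_{B_R(x)}|\nabla\xi|\leq CR^{m-1}$.
\end{lem}

\begin{proof}
By \eqref{divT}, $\nabla\xi=\int(\Delta_xU\,\nabla_xU-D_x^2U\,\nabla_xU)\,d\lambda$. A symmetric matrix $H$ and a unit vector $\nu$ satisfy $|(\tr H)\nu-H\nu|^2\leq n(|H|^2-|H\nu|^2)$. Stability, tested with $|\nabla_xU|\eta(x)$, gives the inequality of Sire and Valdinoci \cite{SiV},
\[\iint\bigl(|D^2_xU|^2-|\nabla_x|\nabla_xU||^2\bigr)\eta^2\,d\lambda\,dx\leq\int b\,|\nabla\eta|^2dx.\]
Thus, by Cauchy--Schwarz, $\int_{B_R(x)}|\nabla\xi|\leq CR^{m-1}\Phi(x,2R)$. It remains to bound $\Phi$.

By \eqref{growth}, \eqref{Wlow} and \eqref{tail}, $\Lambda=\sup_R\Phi(0,R)$ is finite. Hence $\limsup_{R\to\infty}\Phi(x,R)\leq\Lambda$ for every $x$. Fix $x$, let $r\geq1$ be the least number such that $\Phi(x,\cdot)\leq\Lambda+1$ on $[r,\infty)$, and let $R\geq r$. The Sobolev inequality gives $\|\xi\|_{L^{n/m}(B_R(x))}\leq CR^{m-1}$. For $1\leq t\leq R$ we have $|\{\delta\leq t\}\cap B_R(x)|\leq Ct^nR^m$. Therefore
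\[\int_{B_R(x)}|\xi|\leq CtR^{m-1/n}+Ct^{1-\alpha}R^m.\]
With $t=R^{1/(2n)}$ this is at most $CR^{m-\gamma}$, for some $\gamma>0$. By \eqref{mono}, $\Phi(x,r)\leq\Lambda+Cr^{-\gamma}$. If $r>1$ the left hand side equals $\Lambda+1$. So $r\leq C$, and the lemma follows.
\end{proof}

Consequently $M\leq C$, and
\begin{equation}\label{decay}
\kappa_1*\chi_J\leq C\delta^{-\alpha},\qquad|\nabla_xU|\leq P_y*\rho\leq \frac{C}{\delta+y}.
\end{equation}
We need a second form of stability, which detects the interaction between sheets with opposite orientations. It is of the type used in \cite{CSV,FS}. Let
\[\mathcal N(x)=\int\bigl(\rho(x)\rho(z)-\nabla u(x)\cdot\nabla u(z)\bigr)K(x-z)\,dz,\qquad\tilde b=\int(P_y*\rho)^2d\lambda.\]
By \eqref{decay} and \eqref{bbound}, $\tilde b\leq C\kappa_1*\chi_J$.

\begin{lem}\label{SZ}
For all $\eta\in C_c^\infty(\R^n)$ we have $\int\mathcal N\eta^2\leq\int\tilde b\,|\nabla\eta|^2$.
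\end{lem}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be the bilinear form of $(-\Delta)^s$. Since $(P_y*\rho)\eta$ is an extension of $\rho\eta$,
\[\langle\rho\eta,\rho\eta\rangle\leq\iint\bigl|\nabla\bigl((P_y*\rho)\eta\bigr)\bigr|^2d\lambda\,dx=\langle\rho,\rho\eta^2\rangle+\int\tilde b\,|\nabla\eta|^2.\]
By \eqref{stable}, the left hand side is at least $\int(1-3u^2)\rho^2\eta^2=\sum_i\langle\partial_iu,\eta^2\partial_iu\rangle$. This last sum equals $\langle\rho,\rho\eta^2\rangle+\int\mathcal N\eta^2$.
\end{proof}

We measure how far $u$ is from a layer near $x$ by
\[a(x)=\min_{|\omega|=1}\kappa_0*(\rho-\omega\cdot\nabla u)(x).\]
It satisfies $|\nabla a|\leq Ca$ and $\mathcal N\geq c\rho a$.

Suppose that $\delta(x_k)$ is bounded and $a(x_k)\to0$. Then a subsequence of $u(x_k+\cdot)$ converges smoothly to a monotone function of one variable. This function and its limits at infinity are stable solutions, while the constant $0$ is not. So it is a layer. For a layer $\tilde b=b$, and $\xi=0$ by \eqref{divT}. Thus, by dominated convergence, and locally uniformly in $z$,
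\begin{equation}\label{layer}
(u,\E,\tilde b,Q)(x_k+z)\longrightarrow\bigl(u_0,\,b_0,\,b_0,\,b_0\,\omega\otimes\omega\bigr)(\omega\cdot z+t),
\end{equation}
where $b_0>0$ is the function $b$ of $u_0$. We put $\sigma=\int_\R b_0$.

By \eqref{layer} we can fix $a_0>0$ such that $\{u=0\}\cap B_1(x)$ is a single almost flat disc, on which $\rho\geq c$, whenever $u(x)=0$ and $a(x)\leq a_0$. Let
\[\Sigma=\{u=0,\ a<a_0\},\]
and let $\nu$ and $A$ be its normal and second fundamental form.

\begin{lem}\label{good}
We have $\Hm(\Sigma\cap B_R(x))\leq CR^mM(x,R)$ and, for every $L$,
\[\int_{\{\delta\leq L\}\cap B_R(x)}a+\int_{\Sigma\cap B_R(x)}(a+|A|^2)\leq C_LR^{m-2}M(x,R).\]
In particular, $\{u=0,\ a\geq a_0/2\}\cap B_R(x)$ can be covered by $CR^{m-2}$ unit balls.
\end{lem}

\begin{proof}
The area bound is clear. Since the constant $0$ is unstable, compactness gives $r$ and $c>0$, depending on $L$, such that $\int_{B_r(z)}\rho\geq c$ when $\delta(z)\leq L$. So the first integral is at most $C\int_{B_{R+r}(x)}\mathcal N$, which is bounded by Lemma \ref{SZ} and \eqref{tail}. The bound for $\int_\Sigma a$ and the covering follow, because $|\nabla a|\leq Ca$.

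It remains to check that $|A|^2\leq Ca$ at $z\in\Sigma$. Let $\omega$ attain the minimum in $a(z)$, and let $w$ be the derivative of $u$ in a unit direction orthogonal to $\omega$. Then $w^2\leq2\rho(\rho-\omega\cdot\nabla u)$, and Lemma \ref{point} gives $|w(z)|+|\nabla w(z)|\leq C\sqrt{a(z)}$. Since $\rho(z)\geq c$, this bounds the derivatives of $\nabla u/\rho$ at $z$ by $C\sqrt{a(z)}$.
\end{proof}

\begin{lem}\label{lower}
If $x\in I$, then $\mu(x,R)\geq c$ and $\Phi(x,R)\geq c$. Moreover, for all $x\in\R^n$ and $r\geq1$,
\begin{equation}\label{vol}
|\{\delta\leq r\}\cap B_R(x)|\leq CrR^m,\qquad\int_{B_R(x)}|\xi|\leq CR^{m-\vartheta}.
\end{equation}
\end{lem}

\begin{proof}
Fix $x\in I$. We use the Michael--Simon inequality \cite{MS} on $\Sigma$,
\[\|\varphi\|_{L^{m/(m-1)}}\leq C\int\bigl(|\nabla\varphi|+|A||\varphi|\bigr),\]
where $\varphi$ is the product of a cutoff at scale $R$ and a function of $a$ which equals $1$ on $[0,a_0/2]$ and vanishes near $a_0$. By Lemma \ref{good}, the right hand side is at most $CR^{m-1}M(R)$. By \eqref{layer}, each point of $J$ at which $a$ is small enough is at bounded distance from a unit disc of $\Sigma\cap\{a\leq a_0/2\}$. The other points of $J\cap B_R(x)$ have measure at most $CR^{m-2}M(R)$. Hence
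\[M(R/2)\leq\tfrac12M(R)+2^m\mu(R)\leq\Bigl(\tfrac12+CM(R)^{\frac1{m-1}}+CR^{-2}\Bigr)M(R).\]
If $M(R)$ were very small, it would therefore remain so down to a fixed radius. This is impossible since $B_1(x)\subset J$. So $M\geq c$. As $\mu$ is bounded, it follows that $\mu(2^jR)\geq c$ for a fixed $j$ and all $R$. This proves the first assertion.

The volume bound now follows by covering $I$ with balls of radius $r$. It shows that $\delta\geq cr$, and thus $|\xi|\leq Cr^{-\alpha}$, on half of any cube of side $r$. For $r\leq R$, the set $\{\delta\leq r\}\cap B_R(x)$ is covered by $C(R/r)^m$ such cubes. The Poincar\'e inequality in each of them, Lemma \ref{upper} and \eqref{tail} give
\[\int_{B_R(x)}|\xi|\leq CrR^{m-1}+Cr^{1-\alpha}R^m.\]
We take $r=R^{1/\alpha}$ and note that $1-1/\alpha>\vartheta$.
\end{proof}

\section{Blow-downs and sheets}\label{sec3}

A \emph{blow-down} is a sequence $(x_k,R_k)$ with $R_k\to\infty$ and $\delta(x_k)=O(R_k)$. Along it we use the variable $z=(x-x_k)/R_k$, and we regard $\E$, $\tilde b$, $Q$ and $\rho$, multiplied by $R_k$, as densities of measures in $z$. Convergence of closed sets is in the local Hausdorff sense.

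We will use two theorems on stable minimal hypersurfaces in $\R^7$. The first is due to Wickramasekera \cite{Wi}. A stationary integral $6$-varifold is supported on a smooth embedded hypersurface if the orientable parts of its regular set are stable, and no tangent cone is supported on three or more half-hyperplanes with a common boundary. The second is due to Schoen and Simon \cite{SS}. A connected, properly embedded, stable minimal hypersurface without boundary, whose area in $B_R$ is $O(R^6)$, is a hyperplane.

The proof of the next result follows the scheme of Tonegawa and Wickramasekera \cite{TW} for $s=1$. Step 2 is as in \cite{Le}.

\begin{prop}\label{blow}
Every blow-down has a subsequence for which the following holds. There are finitely many parallel hyperplanes $\Pi_j$, with normal $\omega$, and integers $q_j\geq1$ such that, with $V=\sum_jq_j\Hm|_{\Pi_j}$:
\begin{itemize}
\item[(a)] $\E\rightharpoonup\sigma V$, $\tilde b\rightharpoonup\sigma V$, $Q\rightharpoonup\sigma(\omega\otimes\omega)V$, and $\rho\rightharpoonup2V$.
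\item[(b)] $I$ converges to $\spt V$.
\item[(c)] Outside $\spt V$, $u$ converges locally uniformly to a function $u_\infty$ with values $\pm1$, which changes sign across $\Pi_j$ if and only if $q_j$ is odd.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\Sigma_k$ be the rescaled $\Sigma$. By Lemma \ref{good}, its area and $\int_{\Sigma_k}|A|^2$ are locally bounded. A subsequence converges to a varifold $V$. In a fixed ball, each density in (a) has mass $O(t^{1-\alpha})$ in $\{\delta\geq t\}$, and mass $o(1)$ in $\{\delta\leq t,\ a\geq\eps\}$. In the remaining set we use \eqref{layer} and integrate along the normals of $\Sigma$. Letting $k\to\infty$, $\eps\to0$ and $t\to\infty$, in this order, we get (a) with $\omega$ replaced by the normal of $V$. In particular $V$ is stationary, by \eqref{divT}. Lemma \ref{lower} gives (b).

By the coarea formula, in any given ball there are $t_k\in(a_0/2,a_0)$ such that the perimeter of $\{a<t_k\}$ in $\Sigma_k$ is $O(1/R_k)$. These pieces of $\Sigma_k$ have bounded first variation and converge to $V$. By Allard's compactness theorem \cite{Al}, $V$ is integral.

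\emph{Step 2.} The regular part of $V$ is stable. Let $X$ be a smooth vector field with compact support, and let $\Psi_t=\mathrm{id}+tX$. The energy of $U(\Psi_t^{-1}(x),y)$ over a ball containing $\spt X$ is
\[\int\Bigl(\E-\frac b2+\frac12\tr\bigl(D\Psi_t^{-T}Q\,D\Psi_t^{-1}\bigr)\Bigr)\det D\Psi_t\,dx.\]
Its second derivative at $t=0$ is nonnegative, by \eqref{stable} and the minimizing property of the extension. By Step 1, the same holds for
\[\int\tfrac12\bigl(1+p_t^2\bigr)\det D\Psi_t\,dV,\qquad p_t=|D\Psi_t^{-T}\nu|.\]
Let $X$ be supported near an orientable piece of the regular set, normal to it, and constant along short normal segments. Then $p_t=1+O(t^2)$ on $\spt V$. So the last integral differs by $O(t^4)$ from the deformed area $\int p_t\det D\Psi_t\,dV$, and the claim follows.

\emph{Step 3.} Suppose that, in suitable coordinates, $V$ coincides with $q$ times $\{z_n=0\}$ near a cylinder $\overline{B'}\times[-t,t]$. We claim that, for $z'\in B'$ outside a set of measure $o(1)$, the segment $\{z'\}\times[-t,t]$ contains exactly $q$ zeros of $u$. Moreover, they belong to $\Sigma_k$ and satisfy $|z_n|+|\nu'|=o(1)$.

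Let $\varphi$ be a Lipschitz function of $(a,z_n,\nu_n)$ which equals $1$ when $a\leq a_0/2$, $|z_n|\leq t/2$, $|\nu_n|\geq3/4$, and is supported in $\{a<a_0,\ |z_n|<t,\ |\nu_n|>1/2\}$. Let $n_k(z')$ be the sum of $\varphi$ over the points of $\Sigma_k$ on the segment. By the area formula, $n_k\rightharpoonup q$ and $\int|\nabla n_k|\leq C\int_{\Sigma_k}|\nabla\varphi|\leq C$. Hence $n_k\to q$ in $L^1(B')$. The zeros with $a\geq a_0/2$ project onto a set of measure $o(1)$, by Lemma \ref{good}. For each $\eps>0$, so do the points of $\Sigma_k$ with $|z_n|+|\nu'|\geq\eps$, by varifold convergence. This proves the claim.

\emph{Step 4.} Suppose that a tangent cone of $V$ is supported on $\bigcup_j\ell_j\times\R^{m-1}$, where the $\ell_j\subset\R^2$ are at least three distinct rays from the origin. By a diagonal argument, this cone is itself the limit of $\Sigma_k$ for some blow-down. Let $\gamma$ be a weak limit of $|A|^2\Hm|_{\Sigma_k}$. For each small $r$, some closed ball of radius $r$ centered on $\{0\}\times\R^{m-1}$ has $\gamma$-measure at most $Cr^{m-1}=o(r^{m-2})$. Rescaling these balls and taking another diagonal sequence, we may assume that $\int_{\Sigma_k\cap B_3}|A|^2\to0$.

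Consider the discs $\overline{B_1^2}\times\{z''\}$, with $|z''|<1$. Outside a set of $z''$ of measure $o(1)$, the following holds, by Lemma \ref{good}, Sard's theorem and the coarea formula. The disc contains no zero of $u$ with $a\geq a_0/2$. It meets $\Sigma_k$ in disjoint smooth curves without interior endpoints. The integral of $|A|$ along these curves is $o(1)$, so that $\nu$ has oscillation $o(1)$ on each of them.

Let $\ell_1$ and $\ell_2$ be two rays which are not collinear. By Step 3 we can choose $z''$ so that, in addition, for $j=1,2$ one of the curves passes $o(1)$-close to $\ell_j\cap B^2_{1/2}$, with $\nu$ tending to a normal of $\ell_j\times\R^{m-1}$. This curve converges in $C^1$ to the diameter which contains $\ell_j$. So the two curves are distinct and intersect, a contradiction.

By the two theorems quoted above, $\spt V$ is a union of disjoint hyperplanes. There are finitely many, by Lemma \ref{upper}. Finally, (c) follows from \eqref{decay}, Lemma \ref{point} and Step 3.
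\end{proof}

By \eqref{mono} and \eqref{vol}, $\Phi(x,R)$ has a limit as $R\to\infty$, which does not depend on $x$. We write it as $\sigma|B_1'|N$, and we have $\Phi(x,R)\leq\sigma|B_1'|N+CR^{-\vartheta}$. Therefore $\sum_jq_j\leq N$ for every blow-down. When $x_k=0$, the limit $V$ is a hyperplane through the origin with multiplicity $N$. In particular, $N$ is a positive integer.

We now number the sheets consistently at all points and scales. No regularity is claimed for the sets below.

\begin{lem}\label{sheets}
There are closed sets $E_1\supset\dots\supset E_N$, with boundaries $S_i=\partial E_i$, for which the following holds along a subsequence of any blow-down. For each $i$, the sets $E_i$ and $\overline{\R^n\setminus E_i}$ converge to two complementary closed half-spaces, or to $\R^n$ and $\emptyset$ in some order. Moreover, $V=\sum_{i=1}^N\Hm|_{\lim S_i}$.
\end{lem}

\begin{proof}
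By a \emph{staircase} we mean a function $F(z)=F_0(\omega\cdot z)$, where $F_0:\R\to\mathbb Z$ is monotone with total jump at most $N$. The measure $|DF|$ determines $F$ almost everywhere, up to an isometry $p\mapsto\pm p+c$ of $\mathbb Z$.

By Proposition \ref{blow}, for $x\in I$ and integers $j\geq j_0$ we can choose a staircase $F_{x,j}$, with a jump across a hyperplane through $x$, as follows. After rescaling with center $x$ and radius $2^j$, the measure $\E-\sigma|DF_{x,j}|$ tends weakly to zero as $j\to\infty$, uniformly in $x$. For $x=0$ we take a single jump of size $N$.

Call $(x,j)$ and $(\bar x,\bar\jmath)$ \emph{neighbors} if $|j-\bar\jmath|\leq1$ and $|x-\bar x|\leq2^{\min\{j,\bar\jmath\}}$. Staircases are compact in $L^1_{\rm loc}$ up to additive integers, and $|DF|$ is continuous under this convergence. So for each pair of neighbors there is an isometry $\iota$ of $\mathbb Z$ such that $F_{\bar x,\bar\jmath}-\iota\circ F_{x,j}$, once rescaled, tends to zero in $L^1_{\rm loc}(\R^n)$ as $j\to\infty$, uniformly in the pair. We say that the neighbors \emph{match} if $\iota$ is the identity. Any other isometry fixes at most one integer, and thus changes $F_{x,j}$ in a half-space whose boundary contains $x$. Hence, if $j_0$ is large, two neighbors match whenever they are joined by a chain of at most three matching pairs.

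We normalize the staircases by composing them with isometries. Let $F_{0,j_0}$ take the values $0$ and $N$, and let $(0,j+1)$ match $(0,j)$. Then all $F_{0,j}$ take the values $0$ and $N$. For $x\neq0$, let $(x,j)$ match $(0,j)$ if $2^j\geq|x|$, and $(x,j+1)$ otherwise. By the chain property, $(x,j)$ always matches $(x,j+1)$. Neighbors $(x,j)$ and $(\bar x,j)$ also match. This is clear for large $j$, and it follows for all $j$ by downward induction.

If a staircase takes the value $p$ at $z$, it is $\geq p$ on one side of a hyperplane through $z$ and $\leq p$ on the other. Therefore the convex hull of $F_{x,j}(B_{2^j}(x))$ increases with $j$, and it is contained in $[0,N]$.

For $\zeta\in\R^n$, choose a nearest point $x(\zeta)\in I$, and let $j(\zeta)\geq j_0$ be the least integer with $|\zeta-x(\zeta)|<2^{j(\zeta)}$. Define
\[\Theta(\zeta)=F_{x(\zeta),j(\zeta)}(\zeta)\in\{0,\dots,N\},\qquad E_i=\overline{\{\Theta\geq i\}}.\]

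Consider a blow-down. We may assume that $x_k\in I$ and $R_k=2^{j_k}$. A subsequence of the rescaled $F_{x_k,j_k}$ converges to a staircase $F$ with $|DF|=V$. The lemma follows if we show this: when $\zeta_k=x_k+R_kz_k$ and $z_k\to z$, every limit point of $\Theta(\zeta_k)$ lies between the two one-sided limits of $F$ at $z$.

Fix a small $t>0$, and let $l_k\geq j(\zeta_k)$ be the least integer with $2^{l_k}\geq tR_k$. A chain of matching pairs of bounded length joins $(x(\zeta_k),l_k)$ to $(x_k,j_k)$. So the rescaled $F_{x(\zeta_k),l_k}$ also converge to $F$ in $L^1_{\rm loc}$, and by monotonicity they converge locally uniformly outside $\spt V$. If $z\notin\spt V$, then $l_k=j(\zeta_k)$ for small $t$ and large $k$, by Proposition \ref{blow}(b). Thus $\Theta(\zeta_k)\to F(z)$. If $z\in\spt V$, then $2^{j(\zeta_k)}=o(R_k)$. By the previous property of convex hulls, $\Theta(\zeta_k)$ lies in the convex hull of $F(B_{3t}(z))$ for large $k$. This proves the claim.
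\end{proof}

Let $\delta_i=1+\dist(\cdot,S_i)$, and let $\hat\delta$ be the second smallest of $\delta_1,\dots,\delta_N$, with $\hat\delta=\infty$ if $N=1$. In given orthonormal coordinates, $Q'$ denotes the upper left $m\times m$ block of $Q$.

\begin{lem}\label{cons}
The following hold.
\begin{itemize}
\item[(i)] $c\delta\leq\min_i\delta_i\leq C\delta$.
\item[(ii)] There are $r_0,c_0>0$ such that, in any orthonormal coordinates, if $x,z\in S_i$, $r=|x-z|\geq r_0$ and $|x_n-z_n|\geq|x'-z'|$, then $\int_{B_r(x)}\tr Q'\geq c_0r^m$.
\item[(iii)] Let $d=R^{2/(1+\alpha)}$. Then $\int_{B_R(x)}\hat\delta^{-1-\alpha}\leq CR^md^{-\alpha}$. For $t\geq1$, the set where $\hat\delta\notin[d/t,td]$ contributes at most $Ct^{-1}R^md^{-\alpha}$.
\end{itemize}
\end{lem}

\begin{proof}
Along any blow-down, $I$ and $\bigcup_iS_i$ have the same limit. So they are at finite Hausdorff distance, which is (i). If (ii) failed, a blow-down with centers $x$ and radii $r$ would have $\omega'=0$, by Proposition \ref{blow}(a). But the hyperplane $\lim S_i$ would contain the origin and a unit vector $z$ with $|z_n|\geq|z'|$, a contradiction.

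For (iii), we claim that if $r$ is large and $\hat\delta(z)\leq r$, then
\[\int_{B_{2r}(z)}(\rho-e\cdot\nabla u)\geq cr^m\qquad\text{for all unit vectors }e.\]
Otherwise there is a blow-down with $2V=e\cdot Du_\infty$ in $B_2$, in which the hyperplanes that meet $\overline{B_1}$ have total multiplicity at least $2$. The jumps of $u_\infty$ have size $2$, so these hyperplanes have multiplicity one, and $u_\infty$ jumps in the same direction across two consecutive ones. This is absurd.

Thus $a\geq cr^{-1-\alpha}$ in $B_{2r}(z)$, and $\int_{J\cap B_{2r}(z)}a\geq cr^{m-1-\alpha}$ by Lemma \ref{lower}. Lemma \ref{good} and a covering argument give $|\{\hat\delta\leq r\}\cap B_R(x)|\leq Cr^{2+\alpha}R^{m-2}$ for $1\leq r\leq R$. We use this for dyadic $r\leq d$, and \eqref{vol} for dyadic $r\geq d$. Since $R^{m-2}d=R^md^{-\alpha}$, we obtain (iii).
\end{proof}

We separate the sheets with the partition of unity $\psi_i=\delta_i^{-3}/\sum_j\delta_j^{-3}$. Since $\nabla\psi_i=3\sum_{j\neq i}\psi_i\psi_j\nabla\log(\delta_j/\delta_i)$, we have $|\nabla\psi_i|\leq C\delta^2\hat\delta^{-3}$. Recalling that $\E\leq C\delta^{-\alpha}$, we get
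\begin{equation}\label{psi}
\psi_i\,\E\leq C\delta_i^{-\alpha},\qquad|\nabla\psi_i|\leq C\hat\delta^{-1},\qquad|T||\nabla\psi_i|\leq C\hat\delta^{-1-\alpha}.
\end{equation}

\section{The equations of the sheets}\label{sec4}

The next proposition is the core of the paper. We often omit the index $k$.

\begin{prop}\label{linear}
Let $R_k\to\infty$, $d_k=R_k^{2/(1+\alpha)}=R_k^{1-\vartheta}$, and $d_k\leq h_k=o(R_k)$. For each $k$ choose an origin and orthonormal coordinates. Assume that in these coordinates the blow-down $(0,R_k)$ converges to $\{z_n=0\}$ with multiplicity $N$, that each $E_i$ converges to $\{z_n\geq0\}$, and that
\begin{equation}\label{height}
\limsup_{k\to\infty}\frac1{hR^m}\int_{B_{LR}}|x_n|\,\E<\infty\qquad\text{for every }L\geq1.
\end{equation}
Then there are $G_1\leq\dots\leq G_N$ in $L^1_{\rm loc}(\R^m)$ such that, along a subsequence,
\begin{equation}\label{conv}
\frac1{hR^m}\int_{B_{LR}}\bigl|x_n-h\,\ell(x'/R)\bigr|\,\E\longrightarrow\sigma\sum_i\int_{B_L'}|G_i-\ell|
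\end{equation}
for every $L$ and every affine function $\ell$. Moreover:
\begin{itemize}
\item[(A)] If $h_k/d_k\to\infty$, then each $G_i$ is harmonic.
\item[(B)] If $h_k=d_k$, then $v_i=G_{i+1}-G_i>0$ almost everywhere,
\begin{equation}\label{system}
\Delta G_i=\frac{4c_\alpha}{\alpha\sigma}\sum_{j\neq i}(-1)^{i+j}\,\frac{\operatorname{sign}(j-i)}{|G_j-G_i|^{\alpha}}
\end{equation}
in the sense of distributions, and
\begin{equation}\label{stabsys}
\frac{8c_\alpha}\sigma\sum_{i=1}^{N-1}\int v_i^{-1-\alpha}\eta^2\leq\frac N2\int|\nabla\eta|^2\qquad\text{for all }\eta\in C_c^\infty(\R^m).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
We fix $L$, allow constants to depend on it, and take $k$ large. A diagonal argument in $L$ is understood. Set
\[\tau=h/R\to0,\qquad\eps=\tau^{1/n},\qquad\mathcal C_L=B'_{LR}\times(-R,R).\]
Since $\tau\geq R^{-\vartheta}$, we have $R^{1-\alpha}\leq\tau^{1+\alpha}$.

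\emph{Step 1. Height and tilt.} If $x\in I\cap B_{10LR}$ and $|x_n|\geq2$, then $B_{|x_n|/2}(x)$ contributes at least $c|x_n|^{n}$ to $\int|x_n|\E$, by Lemma \ref{lower}. So $|x_n|\leq C\eps R$ on $I\cap B_{10LR}$, by \eqref{height}. Let $\mathcal O=\{|x_n|\geq C'\eps R\}\cap B_{2LR}$, with $C'$ large. There $\delta\geq|x_n|/2$, and hence
\begin{equation}\label{far}
\int_{\mathcal O}|x_n|\,\E\leq CR^{m+2-\alpha}\leq C\eps hR^m.
\end{equation}
Next, $T_{nn}=\xi+\tr Q'$. We test \eqref{divT} with $x_ne_n$ times a cutoff at scale $R$. By \eqref{height} and \eqref{vol},
\begin{equation}\label{tilt}
\int_{B_{10LR}}\tr Q'\leq C\tau R^m.
\end{equation}

\emph{Step 2. Graphs.} For $|x'|<LR$, let $g_i(x')$ be the least $t\geq-R$ with $(x',t)\in E_i$. Then $(x',g_i(x'))\in S_i$, $g_1\leq\dots\leq g_N$, and $|g_i|\leq C\eps R$.

We enlarge $r_0$ so that $J$ lies in the $r_0$-neighborhood of $\bigcup_iS_i$. Call $x\in\bigcup_iS_i\cap\mathcal C_{3L}$ \emph{bad} if $\int_{B_r(x)}\tr Q'\geq c_0r^m$ for some $r\in[r_0,4R]$. Let $Z$ be the union of all these balls, and let $Z'$ be its projection onto $\R^m$. By Vitali's covering lemma, \eqref{tilt} and Lemma \ref{upper},
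\[|Z'|+|J\cap Z|\leq C\tau R^m.\]
If $x\in S_i\cap\mathcal C_{3L}$ is not bad, Lemma \ref{cons}(ii) gives
\begin{equation}\label{cone}
|z_n-x_n|\leq|z'-x'|+r_0\qquad\text{for all }z\in S_i\cap B_{4R}(x).
\end{equation}

Each point of $J^*=J\cap\mathcal C_{2L}\setminus Z$ is within distance $r_0$ of a point of some $S_i$ which is not bad. By \eqref{cone}, the vertical sections of $J^*$ have bounded length. So $\kappa_1*\chi_{J^*}$ has bounded integral on every vertical line. In $\mathcal C_L$ we have $\E\leq C\kappa_1*(\chi_{J^*}+\chi_{J\cap Z})+CR^{-\alpha}$. Therefore
\begin{equation}\label{badcol}
\int_{\mathcal C_L\cap\{x'\in Z'\}}\E\leq C\tau R^m.
\end{equation}
On the other hand, by \eqref{cone} and \eqref{psi},
\begin{equation}\label{goodcol}
\psi_i\,\E\leq C\bigl(1+|x_n-g_i(x')|\bigr)^{-\alpha}\qquad\text{in }\mathcal C_L\cap\{x'\notin Z'\}.
\end{equation}
Combining \eqref{far}, \eqref{tilt}, \eqref{badcol} and \eqref{goodcol}, we obtain
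\begin{equation}\label{errors}
\int_{\mathcal C_L}|x_n-g_i|\,\psi_i\,\E+\int_{\mathcal C_L}|x_n|\tr Q'\leq C\eps hR^m.
\end{equation}

Let $\phi=\phi(x_n)$ be a standard cutoff supported in $(-R,R)$ and equal to $1$ in $[-R/2,R/2]$. Put $\sigma_i(x')=\int\phi\,\psi_i\,\E\,dx_n$ for $x'\notin Z'$, and $\sigma_i=\sigma$ on $Z'$. By \eqref{goodcol} and \eqref{Wlow}, $c\leq\sigma_i\leq C$. The function
\[x'\mapsto\int_{|x_n-g_i(x')|<1}\bigl(a+\tr Q'+\hat\delta^{-1-\alpha}\bigr)dx_n\]
has average $o(1)$ in $B'_{LR}$, by Lemma \ref{good}, \eqref{tilt} and Lemma \ref{cons}. Along points $x'\notin Z'$ where it tends to zero, \eqref{layer} holds around $(x',g_i(x'))$ with $\omega=\pm e_n$, and $\psi_i\to1$ there. So $\sigma_i(x')\to\sigma$, by \eqref{goodcol}. Hence $\tilde\sigma_i(z')=\sigma_i(Rz')$ tends to $\sigma$ in measure in $B_L'$. Define
\[\tilde g_i(z')=\frac{g_i(Rz')}h,\qquad H_i(z')=\frac1h\int x_n\,\phi\,(\psi_i\,\E)(Rz',x_n)\,dx_n.\]
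By \eqref{height}, $H_i$ is bounded in $L^1(B'_L)$. By \eqref{errors} and \eqref{badcol},
\begin{equation}\label{Hg}
\|H_i-\tilde\sigma_i\tilde g_i\|_{L^1(B_L')}\leq C\eps.
\end{equation}

\emph{Step 3. Compactness.} For $\zeta\in C_c^\infty(B'_{LR})$, the vector field $Y=(x_n\nabla\zeta,-\zeta)$ has symmetric gradient $x_nD^2\zeta$. Testing \eqref{divT} with $\phi\psi_iY$, we find
\[\int x_n\phi\psi_i\,\E\,\Delta\zeta=\int x_n\phi\psi_i\,Q':D^2\zeta-\int T\nabla(\phi\psi_i)\cdot Y.\]
After rescaling, this reads $\Delta H_i=f+\dv f'+\dv\dv f''$ in $B_L'$, where
\begin{gather*}
f=\frac{R^2}h\int\bigl(T\nabla(\phi\psi_i)\bigr)_n\,dx_n,\qquad f'=\frac Rh\int x_n\bigl(T\nabla(\phi\psi_i)\bigr)'\,dx_n,\\
f''=\frac1h\int x_n\phi\psi_i\,Q'\,dx_n,
\end{gather*}
all evaluated at $x'=Rz'$. In $\mathcal O$ we have $|T||\nabla(\phi\psi_i)|\leq C|x_n|^{-1-\alpha}$. Using this, \eqref{psi}, Lemma \ref{cons}(iii) and \eqref{errors}, we get
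\[\|f\|_{L^1}\leq C\frac dh+C\tau^\alpha,\qquad\|f'\|_{L^1}\leq C\eps+C\tau^\alpha\eps^{1-\alpha}=o(1),\qquad\|f''\|_{L^1}\leq C\eps.\]

Extend these functions by zero, and let $w$ be the double divergence of the Newtonian potential of $f''$. Then $H_i-w$ is the sum of the potentials of $f$ and $\dv f'$ and of a harmonic function, which is bounded in the sense of distributions. So $H_i-w$ is precompact in $L^1(B'_{L/2})$. By the Calder\'on--Zygmund weak type estimate, $|\{|w|>t\}|\leq C\eps/t$. Thus $w\to0$ in measure, and
\[\int_{B_L'}\min\{|w|,1/\tau\}\leq C\eps\log\frac1{\eps\tau}\longrightarrow0.\]
Since $|\tilde g_i|\leq1/\tau$, we have
\[|\tilde g_i|\leq C|H_i-w|+C\min\{|w|,1/\tau\}+C|H_i-\tilde\sigma_i\tilde g_i|.\]
So $\tilde g_i$ is equi-integrable in $B'_{L/2}$, and a subsequence converges in measure. We conclude that $\tilde g_i\to G_i$ and $H_i\to\sigma G_i$ in $L^1_{\rm loc}(\R^m)$, and that $f\to\sigma\Delta G_i$ as distributions. This proves (A). The limit \eqref{conv} follows from \eqref{far}, \eqref{badcol} and \eqref{errors}.

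\emph{Step 4. Stability of the limit.} From now on $h=d$. Let
\[\mathcal Y(z')=B'_d(Rz')\times(-R/2,R/2).\]
By \eqref{tilt}, along a subsequence and for almost every $z'$, we have $d^{-m}\int_{\mathcal Y(z')}\tr Q'\to0$ and $\tilde g_i(z')\to G_i(z')$ for all $i$. Fix such a $z'$, and consider the blow-down with center $(Rz',0)$ and radius $d$. By Lemma \ref{sheets} and Proposition \ref{blow}(a), $S_i$ converges to the horizontal hyperplane $\Pi_i$ of height $G_i(z')$, and $V=\sum_i\Hm|_{\Pi_i}$.

The rescaled nonnegative measures $\bigl(\rho(x)\rho(\bar x)-\nabla u(x)\cdot\nabla u(\bar x)\bigr)dx\,d\bar x$ converge to
\[4\,V\otimes V-\partial_nu_\infty\otimes\partial_nu_\infty.\]
If two of the $\Pi_i$ coincide, this has positive constant density on some $\Pi_i\times\Pi_i$, where $K$ is not locally integrable. Otherwise, by Proposition \ref{blow}(c), its density on $\Pi_i\times\Pi_{i+1}$ and on $\Pi_{i+1}\times\Pi_i$ is $8$. In both cases,
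\[\liminf_{k\to\infty}\frac{d^{1+\alpha}}{|B'_d|}\int_{\mathcal Y(z')}\mathcal N\geq16\,c_\alpha\sum_{i=1}^{N-1}v_i(z')^{-1-\alpha}\in[0,\infty].\]
We apply Lemma \ref{SZ} to $\eta(x'/R)\phi(x_n)$ and divide by $R^{m-2}$. The right hand side tends to $N\sigma\int|\nabla\eta|^2$, by Proposition \ref{blow}(a). Since $d^{1+\alpha}=R^2$, Fubini's theorem and Fatou's lemma give \eqref{stabsys}. In particular $v_i>0$ almost everywhere.

\emph{Step 5. The force.} Fix $z'$ as above, with all $v_i(z')>0$. Up to a sign and an additive constant, $u_\infty=\sum_j(-1)^j\operatorname{sign}(t-G_j)$, where $t$ is the vertical variable and $G_j=G_j(z')$. For a function $p(t)$ with extension $\bar p(t,y)$, put $\mathcal T[p]=\frac12\int(\bar p_y^2-\bar p_t^2)\,d\lambda$. By \eqref{Uy}, \eqref{decay} and dominated convergence, the rescaled $d^\alpha Te_n$ converges to $\mathcal T[u_\infty]e_n$, locally uniformly outside the $\Pi_j$. The potential does not contribute, because $W(u)\leq C\delta^{-2\alpha}$.

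For smooth $p$, the computation that gave \eqref{divT} shows that $\mathcal T[p]'=p'\,(-\Delta)^sp$. We apply this to even mollifications of $u_\infty$, and use that $(-\Delta)^s\operatorname{sign}(t)=\frac{2c_\alpha}\alpha\operatorname{sign}(t)|t|^{-\alpha}$. The interaction of a jump with itself vanishes by oddness. So $\mathcal T[u_\infty]$ is locally constant outside the points $G_j$, and its jump at $G_i$ is
\[\mathcal J_i=\frac{4c_\alpha}\alpha\sum_{j\neq i}(-1)^{i+j}\,\frac{\operatorname{sign}(i-j)}{|G_i-G_j|^\alpha}.\]
It vanishes on the two unbounded intervals, since it decays at infinity.

By \eqref{psi}, the rescaled $\psi_i$ are uniformly Lipschitz on compact sets, and the rescaled $d^{1+\alpha}T\nabla\psi_i$ are locally bounded. The limit $\psi_i^\infty(t)$ of $\psi_i$ equals $1$ at $G_i$ and $0$ at the other $G_j$. Let
\[f_\Lambda(z')=\frac{d^\alpha}{|B_d'|}\int_{\mathcal Y(z')\cap\{|x_n|<\Lambda d\}}(T\nabla\psi_i)_n,\qquad1\leq\Lambda\leq\infty.\]
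For finite $\Lambda$ and almost every $z'$, we have shown that $f_\Lambda(z')\to\int_{-\Lambda}^\Lambda\mathcal T[u_\infty]\,(\psi_i^\infty)'\,dt$. This limit equals $-\mathcal J_i(z')$ when $\Lambda>\max_j|G_j(z')|$.

The convergence also holds in $L^1_{\rm loc}$. Indeed, $f_\Lambda$ is equi-integrable: by Lemma \ref{cons}(iii), for each $t\geq1$ it is the sum of a function bounded by $C\Lambda t^{1+\alpha}$ and one with $L^1$ norm at most $C/t$. Next, if $\Lambda\geq Ct$, the set $\{\hat\delta\leq td,\ |x_n|\geq\Lambda d\}\cap\mathcal C_L$ has volume at most $CtdR^m/\Lambda$. To see this, cover it with boundedly overlapping balls of radius comparable to $td$, centered on $I$, and use Lemma \ref{lower} and \eqref{height}. Hence
\[\|f_\infty-f_\Lambda\|_{L^1(B'_{L/2})}\leq C/t+Ct^{2+\alpha}/\Lambda.\]
Letting $k$, $\Lambda$ and $t$ tend to infinity, in this order, we get $f_\infty\to-\mathcal J_i$ in $L^1_{\rm loc}$. Finally, $R^2/d=d^\alpha$, so $f_\infty$ is the average of $f$ over balls of radius $\tau$, up to an error $O(\tau^\alpha)$. Thus $\sigma\Delta G_i=-\mathcal J_i$, which is \eqref{system}.
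\end{proof}

\section{Proof of the main result}\label{sec5}

Two more lemmas are needed. The first shows that the critical case (B) does occur. Let
\[\beta(x,R)=\min_\Pi R^{-m-1}\int_{B_R(x)}\dist(\cdot,\Pi)\,\E,\]
where $\Pi$ ranges over affine hyperplanes, and let $\Pi(x,R)$ be a minimizer. Let $\mathcal X=\{0\}$ if $N\geq2$, and $\mathcal X=I$ if $N=1$. Every limit of a blow-down with centers in $\mathcal X$ is a hyperplane through the origin with multiplicity $N$. Hence
\[\bar\beta(R)=\sup\{\beta(x,r):x\in\mathcal X,\ r\geq R\}\longrightarrow0\qquad\text{as }R\to\infty,\]
and the rescaled $\Pi(x_k,R_k)$ converge to that same hyperplane.

\begin{lem}\label{flat}
We have $\bar\beta(R)\leq CR^{-\vartheta}$. Moreover, there are $G_1,\dots,G_N$ as in Proposition \ref{linear}(B).
\end{lem}

\begin{proof}
For $x\in\mathcal X$ and $R$ large, the rescaled $\E$ is close to the measure of a hyperplane. So the $L^1$ norm with weight $\E$ controls the coefficients of an affine function on that hyperplane. It follows that
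\begin{equation}\label{planes}
\Pi(x,R)\text{ and }\Pi(x,2R)\text{ are at distance at most }CR\,\bar\beta(R)\text{ in }B_R(x).
\end{equation}
Let $x_k\in\mathcal X$ and $R_k\to\infty$. Choose coordinates in which $\Pi(x_k,R_k)=\{x_n=0\}$ and the origin is the projection of $x_k$. After a reflection and along a subsequence, the nested sets $E_i$ converge to $\{z_n\geq0\}$. Summing \eqref{planes} over dyadic radii,
\begin{equation}\label{hh}
\int_{B_{LR}}|x_n|\,\E\leq CL^{m+1}\log(2L)\,R^{m+1}\bar\beta(R)
\end{equation}
for each $L\geq1$ and large $k$. Here $C$ depends neither on $L$ nor on the sequence.

We claim that there are $L>1$ and $C$ such that
\begin{equation}\label{iter}
\beta(x,LR)\leq L^{-1/2}\bar\beta(R)+CR^{-\vartheta}\qquad\text{for all }x\in\mathcal X,\ R\geq1.
\end{equation}
Suppose that, for a given $L$, this fails at $(x_k,R_k)$ with $C=k$. Then $R_k\to\infty$, and $h_k=R_k\bar\beta(R_k)$ satisfies $h_k/d_k\to\infty$. By \eqref{hh}, Proposition \ref{linear}(A) applies. By \eqref{conv}, the harmonic functions $G_i$ grow at most like $r\log r$, and $|G_i(0)|\leq C$. So they are affine and, being ordered, they have the same linear part $\ell$. Using \eqref{conv} with this $\ell$, we get $\beta(x_k,LR_k)\leq C_1L^{-1}\bar\beta(R_k)$ for large $k$, with $C_1$ independent of $L$. This is a contradiction if $L>C_1^2$.

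By \eqref{iter}, $\bar\beta(LR)\leq L^{-1/2}\bar\beta(R)+CR^{-\vartheta}$. Since $\vartheta<1/2$, iteration gives $\bar\beta(R)\leq CR^{-\vartheta}$. Now \eqref{hh} shows that \eqref{height} holds with $h_k=d_k$.
\end{proof}

The second lemma is where we use the method of \cite{RO}.

\begin{lem}\label{liouville}
Let $\alpha\geq1$ and $c>0$. There are no smooth functions $w$ and $\mathcal V$ in $\R^6$ such that
\[\Delta w+|\nabla w|^2\leq\frac{\mathcal V}\alpha,\qquad\mathcal V\geq ce^{-(1+\alpha)w},\qquad\int\mathcal V\psi^2\leq\int|\nabla\psi|^2\quad\text{for all }\psi\in C_c^\infty(\R^6).\]
\end{lem}

\begin{proof}
Assume that they exist, and let $\bar w(t)$ be the mean of $w$ on $\{|x|=e^t\}$. We begin with a logarithmic lower bound. By the last inequality, the mean of $\mathcal V$ on $B_{2R}\setminus B_R$ is at most $CR^{-2}$. By Jensen's inequality, there are $t_k\to\infty$ with
\begin{equation}\label{loglow}
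\bar w(t_k)\geq\frac2{1+\alpha}\,t_k-C.
\end{equation}

Now take $\psi=|x|^{-2}\zeta(\log|x|)$, with $\zeta\in C_c^\infty(\R)$, and multiply the first inequality by $\psi^2$. We get $\int(\Delta w+|\nabla w|^2)\psi^2\leq\frac1\alpha\int|\nabla\psi|^2$. In polar coordinates, and using Jensen's inequality on spheres,
\[\int\bigl(\bar w''+4\bar w'+(\bar w')^2\bigr)\zeta^2\,dt\leq\frac1\alpha\int\bigl(4\zeta^2+(\zeta')^2\bigr)dt.\]
After an integration by parts, this becomes
\[\int\bigl((\bar w'+2)\zeta-\zeta'\bigr)^2dt\leq\Bigl(1+\frac1\alpha\Bigr)\int\bigl(4\zeta^2+(\zeta')^2\bigr)dt.\]
Let $\zeta$ be a cutoff equal to $1$ in $[0,t_k]$ and supported in $[-1,t_k+1]$. Then $\int_0^{t_k}(\bar w'+2)^2\leq4(1+1/\alpha)t_k+C$. By Cauchy--Schwarz and \eqref{loglow}, letting $k\to\infty$,
\[\Bigl(2+\frac2{1+\alpha}\Bigr)^2\leq4\Bigl(1+\frac1\alpha\Bigr).\]
This is equivalent to $\alpha^2+\alpha\leq1$, which is false.
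\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $N\geq2$. Let $G_i$ be given by Lemma \ref{flat}, and put $\gamma=8c_\alpha/\sigma$. In \eqref{system}, the sums over $j>i$ and over $j<i$ are alternating, with terms that decrease in size. Hence
\[\Delta G_i\geq-\frac\gamma{2\alpha}\,v_i^{-\alpha},\qquad\Delta G_{i+1}\leq\frac\gamma{2\alpha}\,v_i^{-\alpha},\qquad\text{so that}\quad\Delta v_i\leq\frac\gamma\alpha\,v_i^{-\alpha}.\]
Let $\tilde v_i$ and $\mathcal V_i$ be the convolutions of $v_i$ and $\gamma v_i^{-1-\alpha}$ with a fixed mollifier. By the inequalities of Jensen and H\"older, $\gamma\tilde v_i^{-1-\alpha}\leq\mathcal V_i$ and $\Delta\tilde v_i/\tilde v_i\leq\mathcal V_i/\alpha$. Set
\[w=\frac1{N-1}\sum_{i=1}^{N-1}\log\tilde v_i,\qquad\mathcal V=\frac1{N-1}\sum_{i=1}^{N-1}\mathcal V_i.\]
By convexity, they satisfy the first two inequalities of Lemma \ref{liouville}. The third follows by averaging translates of \eqref{stabsys}, since $N/2\leq N-1$. This is a contradiction.

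Therefore $N=1$ and $\mathcal X=I$. By Lemma \ref{flat} and \eqref{planes}, the direction of $\Pi(x,2^j)$ converges as $j\to\infty$, uniformly in $x\in I$. The limit is the direction of the blow-down $(x,2^j)$, so it does not depend on $x$. After a rotation, all blow-downs with centers in $I$ converge to $\{z_n=0\}$. By Proposition \ref{blow}(b), for each $\eps\in(0,1)$ there is $C_\eps$ such that
\[|x_n-z_n|\leq\eps|x'-z'|+C_\eps\qquad\text{for all }x,z\in I.\]
Thus $I$ lies in the strip $\mathcal S=\{|x_n-g(x')|\leq C_\eps\}$, where $g(x')=\inf_{z\in I}(z_n+\eps|x'-z'|)$ is $\eps$-Lipschitz. By Proposition \ref{blow}(c), $u$ has opposite signs on the two sides of $\mathcal S$. After a reflection, $u\to\pm1$ uniformly as $x_n-g(x')\to\pm\infty$. Also $\delta$ is bounded in $\mathcal S$, so that $\sup_{\mathcal S}|u|<1$ by \eqref{Wlow}.

We finish by sliding, as in \cite{BHM}. Fix a unit vector $e$ with $e\cdot e_n>\eps$, and let $w_t=u(\cdot+te)-u$ for $t>0$. If $w_t\geq0$ in $\mathcal S\cup(\mathcal S-te)$, then $w_t\geq0$ in $\R^n$. Indeed, where $w_t(x)<0$ the values $u(x)$ and $u(x+te)$ lie in the same interval $\pm[\frac9{10},1]$, on which the derivative of $p-p^3$ is less than $-1$. So $(-\Delta)^sw_t\geq-w_t$ there. This is impossible at a negative minimum of a limit of translates of $w_t$.

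In particular, $w_t\geq0$ for large $t$. Let $t_*\geq0$ be the least number such that $w_t\geq0$ for all $t\geq t_*$, and suppose that $t_*>0$. Then $w_{t_*}$ has a positive lower bound in every strip $\{|x_n-g(x')|\leq L\}$. Otherwise, by the strong maximum principle, some limit of translates of $u$ would be periodic in the direction $e$, while having limits $\pm1$ in that direction. By uniform continuity and the previous paragraph, $w_t\geq0$ for $t$ slightly smaller than $t_*$, a contradiction.

Hence $t_*=0$ and $e\cdot\nabla u\geq0$. As $\eps$ is arbitrary, this holds whenever $e\cdot e_n\geq0$. So $u$ is a monotone function of $x_n$ with limits $\pm1$, that is, a layer.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Monotone solutions are stable, so only $n=8$ has to be considered. The limits $u^\pm=\lim_{x_8\to\pm\infty}u$ are stable solutions in $\R^7$. By Lemma \ref{upper}, used in $\R^8$, they satisfy \eqref{growth} in $\R^7$. By Theorem \ref{main}, each of them is $\pm1$ or a layer. It follows that $u$ is a minimizer; see \cite[Section 1.4]{CCS}. If $u^\pm=\pm1$, then $u$ is a layer by \cite{Sa2}.

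Otherwise, one of the sets $\{u>0\}$ and $\{u<0\}$ lies in a half-space. By \cite{SV1,SV2}, its blow-downs subconverge, together with the zero set of $u$, to a nontrivial minimizer of the perimeter and its boundary. This minimizer lies in a half-space, and hence is a half-space. Finally, by \cite{Sa2}, a minimizer whose zero set is flat along a sequence of blow-downs is one-dimensional.
\end{proof}

\begin{rem}
The restriction $n\leq7$ enters twice: through the flatness of stable minimal hypersurfaces in Proposition \ref{blow}, and through the constants in Lemma \ref{liouville}. The hypothesis \eqref{growth} is used only in Lemma \ref{upper}. The proof does not extend to $s\leq\frac12$, where $\kappa_1$ is not integrable and $\sigma$ is infinite.
\end{rem}

\begin{thebibliography}{99}
\small

\bibitem{Al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

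\bibitem{AC} L. Ambrosio, X. Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. 13 (2000).

\bibitem{BHM} H. Berestycki, F. Hamel, R. Monneau, \emph{One-dimensional symmetry of bounded entire solutions of some elliptic equations}, Duke Math. J. 103 (2000).

\bibitem{CC} X. Cabr\'e, E. Cinti, \emph{Sharp energy estimates for nonlinear fractional diffusion equations}, Calc. Var. Partial Differential Equations 49 (2014).

\bibitem{CCS} X. Cabr\'e, E. Cinti, J. Serra, \emph{Stable solutions to the fractional Allen--Cahn equation in the nonlocal perimeter regime}, arXiv:2111.06285.

\bibitem{CSi} X. Cabr\'e, Y. Sire, \emph{Nonlinear equations for fractional Laplacians II}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{CaS} L. Caffarelli, L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007).

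\bibitem{CDSV} H. Chan, S. Dipierro, J. Serra, E. Valdinoci, \emph{Nonlocal approximation of minimal surfaces: optimal estimates from stability}, arXiv:2308.06328.

\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

\bibitem{CLW} H. Chan, Y. Liu, J. Wei, \emph{A gluing construction for fractional elliptic equations. Part I: a model problem on the catenoid}, preprint, 2017.

\bibitem{CSV} E. Cinti, J. Serra, E. Valdinoci, \emph{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. 112 (2019).

\bibitem{DPW} J. D\'avila, M. del Pino, J. Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018).

\bibitem{DDM} J. D\'avila, L. Dupaigne, M. Montenegro, \emph{The extremal solution of a boundary reaction problem}, Commun. Pure Appl. Anal. 7 (2008).

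\bibitem{DSTV} S. Dipierro, J. Serra, R. Tsiamis, E. Valdinoci, \emph{Stable $s$-minimal hypersurfaces in dimensions seven and eight}, arXiv:2611.17249.

\bibitem{FS} A. Figalli, J. Serra, \emph{On stable solutions for boundary reactions: a De Giorgi-type result in dimension $4+1$}, Invent. Math. 219 (2020).

\bibitem{FlS} E. Florit-Simon, J. Serra, \emph{On stable solutions to the Allen--Cahn equation with bounded energy density in $\R^4$}, preprint, 2025.

\bibitem{GG} N. Ghoussoub, C. Gui, \emph{On a conjecture of De Giorgi and some related problems}, Math. Ann. 311 (1998).

\bibitem{Le} N. Q. Le, \emph{On the second inner variation of the Allen--Cahn functional and its applications}, Indiana Univ. Math. J. 60 (2011).

\bibitem{L1} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.

\bibitem{L2} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, \emph{Sheeting property and rigidity for stable solutions to the Allen--Cahn equation}, arXiv:2610.08499.

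\bibitem{MW} L. Ma, J. Wei, \emph{Properties of positive solutions to an elliptic equation with negative exponent}, J. Funct. Anal. 254 (2008).

\bibitem{Me} A. Meadows, \emph{Stable and singular solutions of the equation $\Delta u=1/u$}, Indiana Univ. Math. J. 53 (2004).

\bibitem{MS} J. H. Michael, L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).

\bibitem{OA} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint, 2026, github.com/openai/math.

\bibitem{RO} X. Ros-Oton, \emph{Regularity for the fractional Gelfand problem up to dimension 7}, arXiv:1401.4946.

\bibitem{Sa1} O. Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. 169 (2009).

\bibitem{Sa2} O. Savin, \emph{Rigidity of minimizers in nonlocal phase transitions}, Anal. PDE 11 (2018).

\bibitem{SV1} O. Savin, E. Valdinoci, \emph{$\Gamma$-convergence for nonlocal phase transitions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).

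\bibitem{SV2} O. Savin, E. Valdinoci, \emph{Density estimates for a variational model driven by the Gagliardo norm}, J. Math. Pures Appl. 101 (2014).

\bibitem{SS} R. Schoen, L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{SiV} Y. Sire, E. Valdinoci, \emph{Fractional Laplacian phase transitions and boundary reactions: a geometric inequality and a symmetry result}, J. Funct. Anal. 256 (2009).

\bibitem{To} Y. Tonegawa, \emph{On stable critical points for a singular perturbation problem}, Comm. Anal. Geom. 13 (2005).

\bibitem{TW} Y. Tonegawa, N. Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. 668 (2012).

\bibitem{WW} K. Wang, J. Wei, \emph{Second order estimate on transition layers}, Adv. Math. 358 (2019).

\bibitem{Wi} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014).

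\end{thebibliography}

\end{document}
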